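\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\C{\mathbb C}\def\P{\mathbb P}\def\Q{\mathbb Q}\def\Z{\mathbb Z}
\def\L{\mathbb L}\def\M{\mathfrak M}\def\G{\mathcal G}\def\O{\mathcal O}
\def\F{\mathcal F}\def\bN{\overline N}

\begin{document}

\title{Meromorphic functions sharing preimages of finite sets and the equation $P(f)=Q(g)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $S,S'$ be arbitrary finite subsets of the sphere whose cardinalities exceed an absolute constant, and let $f,g$ be non-constant meromorphic functions with $f^{-1}(S)=g^{-1}(S')$. We prove that there exist non-constant rational functions $P,Q$ such that either $P(f)=Q(g)$, or $P(f),Q(g)$ parametrize a conic of one of two explicit types. For given $S,S'$, all such pairs $f,g$ come from finitely many curves of genus at most one. As an application, we prove the Green--Griffiths--Lang conjecture for every smooth surface $U(x_0,x_1)=V(x_2,x_3)$ of degree at least $10^4$.
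\end{abstract}

\section{Introduction}

In the paper \cite{P1} Pakovich studied the equation
\begin{equation}\label{PQ} P(f)=Q(g),\end{equation}
where $P,Q$ are rational functions and $f,g$ are meromorphic on $\C$, by means of the curve $P(x)-Q(y)=0$. One of the main sources of this equation is the problem of Gross \cite{Gr} on functions sharing sets. In its general form, the problem is to describe, for finite sets $S,S'\subset\C\P^1$, the non-constant solutions of
\begin{equation}\label{sh} f^{-1}(S)=g^{-1}(S').\end{equation}
Throughout, \eqref{sh} is an equality of sets, so that multiplicities are ignored. If \eqref{sh} with $S'=S$ forces $f\equiv g$, then $S$ is called a unique range set.

Any solution of \eqref{PQ} gives a solution of \eqref{sh} with $S=P^{-1}(K)$, $S'=Q^{-1}(K)$, and the question is whether there are others. For polynomials $f,g$ this is well understood (see \cite{Di}, \cite{P2}). For meromorphic functions, the known reductions of \eqref{sh} to \eqref{PQ} concern special sets. For instance, the results of Frank and Reinders \cite{FR} and of Fujimoto \cite{Fu} require $S$ to be the zero set of a polynomial with few distinct critical points compared with its degree. For arbitrary sets the algebraic methods of \cite{P1} do not apply directly, because \eqref{sh} provides no algebraic relation between $f$ and $g$. Some lower bound on the cardinalities is needed for such a relation to exist. Indeed,
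$$f=\frac{e^{z}-1}{e^{\sqrt2 z}-1},\qquad g=\frac{e^{-z}-1}{e^{-\sqrt2 z}-1}$$
share $0,1,\infty$ and are algebraically independent.

In this paper we show that a lower bound on the cardinalities is the only hypothesis needed. Our main result is the following theorem.

\begin{theorem}\label{t1}
There exists an absolute constant $n_0$ with the following property. Let $S,S'\subset\C\P^1$ be finite sets with at least $n_0$ elements each, and let $f,g$ be non-constant meromorphic functions satisfying \eqref{sh}. Then there exist non-constant rational functions $P,Q$ such that either $P(f)=Q(g)$, or
\begin{equation}\label{con}
(P(f),Q(g))=\big(h^2,(h+1)^2\big)\quad\text{or}\quad (P(f),Q(g))=\Big(h+\frac1h,\,h+\frac ch\Big)
\end{equation}
for a meromorphic function $h$ and some $c\in\C^*$.
\end{theorem}

The alternatives \eqref{con} cannot be dropped. Let $f=h^2$, $g=(h+1)^2$. Starting from a general point $u_0$, define $u_1,u_2,\dots$ by applying alternately the involutions $u\mapsto-u$ and $u\mapsto-u-2$. If $h$ omits $u_0$ and $u_{2n}$, then \eqref{sh} holds for the $n$-element sets $\{u_{2i}^2\}_{0\le i<n}$ and $\{(u_{2i+1}+1)^2\}_{0\le i<n}$, although $\C(f)\cap\C(g)=\C$. The second conic is treated in the same way. These examples depend on omitted values, and they disappear for rational and elliptic functions.

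\begin{theorem}\label{t2}
Let $x,y$ be non-constant meromorphic functions on a compact Riemann surface of genus at most one, and let $S,S'$ be finite sets with at least $n_0$ elements each. Then $x^{-1}(S)=y^{-1}(S')$ if and only if there exist non-constant rational functions $P,Q$ and a finite set $K$ such that
$$P(x)=Q(y),\qquad S=P^{-1}(K),\qquad S'=Q^{-1}(K).$$
\end{theorem}

The passage from meromorphic functions to algebraic curves holds with an explicit constant and under weaker assumptions. Denote by $T_f,T_g$ the characteristics of $f,g$, and by $\bN$ the counting function of the set $f^{-1}(S)\cap g^{-1}(S')$.

\begin{theorem}\label{t3}
Let $S,S'$ have $n\ge10^4$ and $m\geq 10^4$ elements. Then there exist finitely many curves of genus at most one in $\C\P^1\times\C\P^1$ such that non-constant meromorphic functions $f,g$ parametrize one of these curves whenever one of the following conditions holds.

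\noindent 1) Every simple $S$-point of $f$ is an $S'$-point of $g$, and every simple $S'$-point of $g$ is an $S$-point of $f$.

\noindent 2) $\bN(r)\ge0.4998\,(nT_f(r)+mT_g(r))$ for all large $r$.
\end{theorem}

Notice that 2) with $1/2$ in place of $0.4998$ is the trivial upper bound for $\bN$, up to $O(1)$. Theorem \ref{t3} implies that the number of functions sharing $S$ with a given function is bounded in terms of $S$ alone. It also implies that $S$ is a unique range set for all meromorphic functions as soon as it is one for elliptic functions and for rational functions of $e^z$. Finally, we deduce from it the following result.

\begin{theorem}\label{t4}
Let $X$ be one of the following surfaces.

\noindent 1) A smooth surface $U(x_0,x_1)=V(x_2,x_3)$ in $\C\P^3$ of degree at least $10^4$.

\noindent 2) A quotient $(Y_1\times Y_2)/\Gamma$ by the diagonal action of a finite group acting faithfully on compact curves $Y_1,Y_2$, where each $Y_i\to Y_i/\Gamma$ is a covering of $\C\P^1$ with at least $10^4$ branch points.

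\noindent Then all non-constant holomorphic maps $\C\to X$ take values in a fixed finite union of rational and elliptic curves.
\end{theorem}

For surfaces in $\C\P^3$, results of this type are known for generic surfaces of large degree \cite{DE} and for special equations with few monomials \cite{Na}. For some product-quotient surfaces see \cite{GRR}. In Theorem \ref{t4} the forms $U,V$ are arbitrary forms without multiple factors.

The function $\rho$ used below is a variant of the standard auxiliary function of uniqueness theory (cf. \cite{FR}, \cite{Fu}). We combine it with auxiliary polynomials and with a zero estimate modelled on Shidlovskii's lemma. First order equations are handled by theorems of McQuillan and Jouanolou. The graph of Section 4 is a version of the generic graph of a correspondence from \cite{Kr}; finite invariant sets of correspondences are studied there and in \cite{Be}.

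The paper is organized as follows. In the second section we show that a counterexample to Theorem \ref{t3} leads to an equation $F(f)=G(g)$ with multivalued $F,G$. In the third section we prove that $F,G$ are algebraic. In the fourth section we study \eqref{sh} on compact curves. The theorems stated above are proved in the fifth section.

\section{Differential equations for $f$ and $g$}

\subsection{Two settings}

In Sections 2 and 3 we assume that $n,m\ge10^4$ and set $\varepsilon=2\cdot10^{-4}$. Applying M\"obius transformations, we may assume that $S,S'\subset\C$. Let $U,V$ be the monic polynomials with simple zeros exactly at $S,S'$. We use the Ahlfors--Shimizu characteristic and set
$$T=T_f+T_g,\qquad \Sigma=nT_f+mT_g\ge10^4\,T,\qquad \mathcal L(r)=\int_1^r\ell(t)\,\frac{dt}t,$$
where $\ell(t)$ is the sum of the spherical lengths of the images of $|z|=t$ under $f$ and $g$. By the length-area inequality, $\mathcal L=o(T)$ outside a set of finite logarithmic measure. We consider the condition
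\begin{equation}\label{hyp}\bN\ge(\tfrac12-\varepsilon)\Sigma-O(\mathcal L+1).\end{equation}
Call an irreducible curve in $\C\P^1\times\C\P^1$ {\it exceptional} if the coordinates $x,y$ are non-constant on it, its genus is at most one, and its normalization has at least $(\frac12-\varepsilon)(n\deg x+m\deg y)$ points over $S\times S'$.

\begin{proposition}\label{main}
{\rm I.} Non-constant meromorphic functions satisfying \eqref{hyp} are algebraically dependent.

\noindent{\rm II.} There are only finitely many exceptional curves.
\end{proposition}

Let $\mathcal B$ be the blow-up of $\C\P^1\times\C\P^1$ at $S\times S'$. Then $K_{\mathcal B}=-2H_1-2H_2+\mathcal E$, where $H_1,H_2$ are the two rulings and $\mathcal E$ is the sum of the curves created by the blow-up.

Observe first that there are only finitely many exceptional curves of each bidegree. Indeed, curves of a given bidegree with genus at most one and given multiplicities at $S\times S'$ form a constructible set. If this set is infinite, it contains a one-parameter family, and the strict transform $D$ of a general member satisfies $K_{\mathcal B}\cdot D\le 2g(D)-2\le0$. This is incompatible with the number of points of an exceptional curve over $S\times S'$.

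We prove I and II simultaneously, by contradiction.

{\it Setting I.} Here $f,g$ are algebraically independent and satisfy \eqref{hyp}, and $\M$ is the field of meromorphic functions. A quantity is {\it negligible} if, for each $\delta>0$, its absolute value is at most $\delta T$ outside a set of finite logarithmic measure.

{\it Setting II.} Here $D_i$ are the normalizations of an infinite sequence of distinct exceptional curves, so that their degrees tend to infinity. Fix a non-zero holomorphic vector field on each $D_i$ and a non-principal ultrafilter. Let $\M$ be the ultraproduct of the fields $\C(D_i)$, with the derivation defined by these vector fields, and let $f,g\in\M$ be the classes of $x,y$. Characteristic means degree, counting function means number of points, and all statements are understood for almost all $i$. A quantity is {\it negligible} if its ratio to $T$ tends to zero along the ultrafilter.

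In both settings $f,g$ are algebraically independent over $\C$, and $T_f,T_g$ are comparable with $T$. We write $o$ for negligible quantities, and call a set of points negligible if its counting function is negligible. The two main theorems and the lemma on the logarithmic derivative hold with errors $o$, also for maps to compact curves and for logarithmic forms on them (see \cite{Ha}, \cite{NW}). In Setting II the main theorems reduce to the equality of the numbers of zeros and poles and to the Riemann--Hurwitz formula.

\subsection{Equations of the first order}

\begin{lemma}\label{first}
The element $s=g'/f'$ is transcendental over $\C(f,g)$.
\end{lemma}

\begin{proof}
Otherwise $(f,g,s)$ lies on an irreducible surface, which carries the foliation $dy=s\,dx$. Choose a smooth projective model $M$ of this surface which dominates $\mathcal B$ and on which the foliation has reduced singularities.

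In Setting II the foliation has infinitely many invariant algebraic curves. By Jouanolou's theorem \cite{Jo} it has a rational first integral. Hence infinitely many $D_i$ have bounded degree, a contradiction.

In Setting I we use the theorem of McQuillan \cite{Mc} (see also \cite{Br}): a Zariski dense entire curve tangent to a foliation with reduced singularities on a smooth projective surface $M$ has a Nevanlinna current $\Theta$ with $K_M\cdot\Theta\le0$. This current is a limit along radii $r_j$ for which the integrated boundary length is small compared with the characteristic. In particular, $\mathcal L(r_j)=o(T(r_j))$. The divisor $K_M$ is the pull-back of $K_{\mathcal B}$ plus an effective divisor. So the first main theorem gives $\bN(r_j)\le(2+o(1))T(r_j)$, contrary to \eqref{hyp}.
\end{proof}

\subsection{Equations of the second order}

Let $E$ be the set of points which are simple $S$-points of $f$ and simple $S'$-points of $g$, and let $E^*$ be the rest of $f^{-1}(S)\cup g^{-1}(S')$. The zeros of $U(f)$ and $V(g)$, counted with multiplicities, have total counting function at most $\Sigma+o$. Therefore \eqref{hyp} gives
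\begin{equation}\label{E}\bN(E^*)\le2\varepsilon\Sigma+o,\qquad \bN(E)\ge(\tfrac12-3\varepsilon)\Sigma-o.\end{equation}
Set
$$\rho=2\frac{U'(f)f'}{U(f)}-2\frac{V'(g)g'}{V(g)}-\frac{f''}{f'}+\frac{g''}{g'}.$$
At a point of $E$ with $f=a$, $g=b$, the Taylor expansion shows that $\rho$ is regular and that $(f':g':\rho)$ lies on the line
$$\ell_{ab}:\ X_2=\alpha(a)X_0-\beta(b)X_1,\qquad \alpha=U''/U',\quad\beta=V''/V'.$$

Let $\mathcal W$ be the space of polynomials $\Psi(x,y;X_0,X_1,X_2)$ which are homogeneous of degree $60$ in $X$ and have degree less than $u=\lfloor0.45n\rfloor+1$ in $x$ and less than $v=\lfloor0.45m\rfloor+1$ in $y$. Its dimension is $uvh_{60}$, where $h_k=(k+1)(k+2)/2$ and $h_{60}=1891$.

\begin{lemma}\label{van}
If $\Psi\in\mathcal W$ and $\Psi(f,g;f',g',\rho)$ vanishes on $E$, then it vanishes identically.
\end{lemma}

\begin{proof}
The poles of $\rho$ are simple and lie at poles of $f,g$, at critical points of $f,g$, or in $E^*$. The critical points have counting function at most $2T+o$. By the lemma on the logarithmic derivative and \eqref{E}, the vector $(1,f',g',\rho)$ has characteristic at most $4T+2\varepsilon\Sigma+o\le4\varepsilon\Sigma+o$. Hence the characteristic of $\Psi(f,g;f',g',\rho)$ is at most $(0.45+240\varepsilon)\Sigma+o=0.498\,\Sigma+o$. But $\bN(E)\ge0.4994\,\Sigma-o$.
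\end{proof}

Since $1891uv>61nm$, some non-zero $\Psi\in\mathcal W$ satisfies
\begin{equation}\label{psi}\Psi(a,b;\cdot)|_{\ell_{ab}}=0\quad\text{for all }(a,b)\in S\times S'.\end{equation}

\begin{proposition}\label{second}
There exist $A,B\in\M$, algebraic over $\C(f)$ and $\C(g)$ respectively, such that
\begin{equation}\label{ode}\rho=Af'-Bg'.\end{equation}
Moreover, as an algebraic function of $x$, the function $A$ is finite and unramified over at least three points of $S$. The same is true for $B$ and $S'$.
\end{proposition}

\begin{proof}
By Lemmas \ref{first} and \ref{van}, the relations between $f,g,f',g',\rho$ which are homogeneous in the last three variables are the multiples of one irreducible polynomial $\Phi$. It involves $X_2$ and divides the polynomial in \eqref{psi}. Let $d_1,d_2,e$ be its degrees in $x,y,X$.

Call $(a,b)\in S\times S'$ {\it good} if $\Phi(a,b;\cdot)$ vanishes on $\ell_{ab}$. Let $\mu nm$ be the number of good pairs, and let $\lambda=\max(d_1/n,d_2/m)$. To make an element of $\mathcal W$ vanish on $E$, it suffices to impose $61$ linear conditions for each good pair and $e$ conditions for each other pair. By Lemma \ref{van}, all solutions are multiples of $\Phi$. Thus
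$$uvh_{60}-(u-d_1)(v-d_2)h_{60-e}\le nm\,(61\mu+e(1-\mu)),$$
and hence
$$0.45^2(h_{60}-h_{60-e})+0.45\lambda h_{60-e}\le61\mu+e(1-\mu)\le 61.$$
Since $h_{60}-h_{54}=351$, we get $e\le5$. Then $h_{60}-h_{60-e}\ge59e$ and $h_{60-e}\ge1596$, so
\begin{equation}\label{num}11.9e+718\lambda\le61\mu+e(1-\mu).\end{equation}
This implies that
\begin{equation}\label{num2}\lambda<0.07,\qquad\mu>11\lambda,\qquad\mu>12(e-1)\lambda\ \text{ if }e\geq 2.\end{equation}
The first two inequalities are immediate. If the third fails, then \eqref{num} gives $11.9e+59\mu/(e-1)\le61\mu+e(1-\mu)$. For $2\le e\le5$ this linear inequality in $\mu$ is false both at $\mu=0$ and at $\mu=1$.

Let us show that $\Phi$ splits into linear forms over $\overline{\C(x,y)}$. Suppose that $e\ge2$ and that $\Phi$ does not divide its Hessian with respect to $X$. After a general linear change of $X$, the resultant of $\Phi$ and its Hessian with respect to $X_2$ has a non-zero coefficient in $\C[x,y]$. This coefficient has bidegree at most $(6e-6)(d_1,d_2)$. It vanishes at each good pair, since the Hessian of a plane curve vanishes on any line contained in the curve. A non-zero polynomial of bidegree $(\delta_1,\delta_2)$ has at most $\delta_1m+\delta_2n$ zeros in $S\times S'$. So $\mu\le12(e-1)\lambda$, contrary to \eqref{num2}. Therefore $\Phi$ divides its Hessian, and the curve $\Phi=0$ is a union of lines:
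$$\Phi=c(x,y)\prod_{i=1}^e(X_2-A_iX_0+B_iX_1),$$
where the pairs $(A_i,B_i)$ are conjugate over $\C(x,y)$.

Write $\Phi(x,y;1,0,t)=c_1(x,y)\Phi_1(x,y,t)^j$, where $\Phi_1$ is irreducible and has the $A_i$ as its roots. Suppose that $\Phi_1$ depends on $y$. If $a$ belongs to more than $d_2$ good pairs, then $\Phi(a,y;1,0,\alpha(a))\equiv0$. Hence $x-a$ divides either $c_1$ or the non-zero polynomial ${\rm Res}_t(\Phi_1,\partial_y\Phi_1)$. There are at most $2ed_1$ such $a$. It follows that $\mu nm\le2ed_1m+d_2n\le11\lambda nm$, contrary to \eqref{num2}. So the $A_i$ are algebraic over $\C(x)$, and similarly the $B_i$ are algebraic over $\C(y)$.

Thus \eqref{ode} holds with $A,B$ in the algebraic closure of $\M$. If $(\tilde A,\tilde B)$ is a conjugate of $(A,B)$ over $\M$, then $A-\tilde A=s(B-\tilde B)$. By Lemma \ref{first} the two pairs coincide, so $A,B\in\M$. Finally, $A$ is finite and unramified outside the zeros of ${\rm Res}_t(\Phi_1,\partial_t\Phi_1)$, and there are at most $9d_1<0.63n$ of these. The same argument applies to $B$.
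\end{proof}

\section{Equation $F(f)=G(g)$}

\subsection{Local analysis}

Let $C_1,C_2$ be the compact Riemann surfaces of the algebraic functions $A,B$. By Proposition \ref{second}, $f,g$ lift to maps $\tilde f,\tilde g$ into $C_1,C_2$. Their characteristics $T_1,T_2$, taken with respect to a point, are comparable with $T$. Define multivalued functions on $C_1,C_2$ by
$$F=\int\frac{e^{\int A\,dx}}{U(x)^2}\,dx,\qquad G=\int\frac{e^{\int B\,dy}}{V(y)^2}\,dy.$$
Their branches differ by affine transformations. Equation \eqref{ode} says that $H''/H'$ is the same for $H=F(\tilde f)$ and $H=G(\tilde g)$. In other words, locally
\begin{equation}\label{FG}F(\tilde f)=c_1G(\tilde g)+c_2,\qquad c_1\in\C^*,\ c_2\in\C.\end{equation}

Let $X\in\C(C_1)$ be a local coordinate at a point $c$. Call $c$ {\it irregular} if $F_{XX}/F_X$ has a multiple pole at $c$. Otherwise $F_X=X^{\theta-1}\cdot(\text{unit})$ for a number $\theta=\theta(c)$. Call $c$ {\it ordinary} if $\theta=1$; all but finitely many points are ordinary. Call $c$ {\it algebraic} if $\theta\in\Q\setminus\{0\}$ and $F={\rm const}+X^\theta\cdot(\text{unit})$. Let $\nu(c)$ be the denominator of $\theta(c)$ if $c$ is algebraic, and let $\nu(c)=\infty$ otherwise. We use the same terms on $C_2$, with a local coordinate $Y$. By Proposition \ref{second}, each of the two curves has at least three points with $\theta=-1$.

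Suppose that at some point $\tilde f,\tilde g$ take the values $c,c'$ with multiplicities $p,q$. By \eqref{FG}, either both $c,c'$ are irregular, or neither is and
\begin{equation}\label{pq}p\,\theta(c)=q\,\theta(c').\end{equation}
Moreover, $c$ is algebraic if and only if $c'$ is. Below we regard $X,Y$ also as elements of $\M$, and set $\sigma=Y'/X'$.

\begin{lemma}\label{germ}
Fix $c,c',p,q$ and formal Laurent series $\varphi,\psi$. Then the points at which $\tilde f,\tilde g$ take the values $c,c'$ with multiplicities $p,q$, and at which $\sigma=\varphi(X)\psi(Y)$ holds as an identity of formal series, form a negligible set.
\end{lemma}

\begin{proof}
Choose $l$ such that $X^l\varphi$ and $Y^l\psi$ are power series. For large $k$ there exists a non-zero polynomial $R$, of degree at most $k$ in each of three variables, such that the power series $(XY)^{lk}R(X,Y,\varphi\psi)$ has no terms of total degree less than $k^{3/2}$. Indeed, there are $(k+1)^3$ unknowns and $(\frac12+o(1))k^3$ linear conditions.

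By Lemma \ref{first}, the element $R(X,Y,\sigma)$ of $\M$ is non-zero. Its characteristic is at most $CkT+o$, with $C$ independent of $k$. At each point under consideration it vanishes to order at least $k^{3/2}-lk(p+q)$. Letting $k\to\infty$, we obtain the lemma.
\end{proof}

\begin{lemma}\label{loc}
Let $c\in C_1$. If $\nu(c)=\infty$, then the $c$-points of $\tilde f$ form a negligible set. If $c$ is algebraic, then outside a negligible set their multiplicities are divisible by $\nu(c)$. If in addition $\theta(c)>0$, then outside a negligible set $\tilde g$ takes ordinary values at these points. The same holds with $\tilde f$ and $\tilde g$ interchanged.
\end{lemma}

\begin{proof}
If $\tilde g$ takes an ordinary value at a $c$-point, then $c$ is algebraic and $\nu(c)\mid p$ by \eqref{pq}. So we may fix a non-ordinary value $c'$ of $\tilde g$. The points with $\max(p,q)>p_0$ have counting function $O(T/p_0)$, so we may also fix $p,q$. We show that Lemma \ref{germ} applies in the following three cases.

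(a) The point $c$ is irregular, or $p\theta(c)\notin\Z$. Then the operator $\xi\mapsto\xi_X+(F_{XX}/F_X)\xi$ is bijective on $\C((X))$. Let $\xi_1(X)$ be the preimage of $1$, and define $\xi_2(Y)$ similarly. Both $\xi_1(X)/X'$ and $\xi_2(Y)/Y'$ solve the equation $\xi'+(H''/H')\xi=1$, which has only one formal Laurent solution. Hence $\sigma=\xi_2(Y)/\xi_1(X)$.

(b) We have $p\theta(c)\in\Z$, but $c$ is not algebraic. Then $dF$ and $dG$ are meromorphic at $c,c'$ and have non-zero residues. If we normalize both residues to be $1$, then \eqref{FG} gives $qF_XX'=pG_YY'$.

(c) The point $c$ is algebraic and $\theta(c)>0$. Normalize the local branches so that $F(c)=G(c')=0$. Then $c_2=0$ in \eqref{FG}, and therefore $\sigma=(G/G_Y)(F_X/F)$.

In the only remaining case, $c$ is algebraic, $\theta(c)<0$ and $\nu(c)\mid p$.
\end{proof}

Set $\chi_j=\chi(C_j)-\sum_{c\in C_j}(1-1/\nu(c))$. Let $N_0$ count the critical points of $\tilde f$ whose images satisfy $\nu=1$. Lemma \ref{loc} and the second main theorem give
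\begin{equation}\label{smt}N_0\le\chi_1T_1+o,\end{equation}
and similarly for $\tilde g$. In particular, $\chi_1,\chi_2\ge0$.

\subsection{Algebraicity of $F$ and $G$}

\begin{lemma}\label{irr}
There are no irregular points.
\end{lemma}

\begin{proof}
Suppose that there is one. Set $\eta_1=(A-2U'/U)dx$ and $\eta_2=(B-2V'/V)dy$. The irregular points are the multiple poles of these forms. Since $\chi_j\ge0$, a curve $C_j$ with an irregular point is rational. So we can write $\eta_j=dR_j+\eta_j^0$, where $\eta_j^0$ has at most simple poles and the poles of the rational function $R_j$ are exactly the irregular points. The element $h=R_1(\tilde f)-R_2(\tilde g)$ of $\M$ does not belong to $\C$. By \eqref{ode},
$$dh=d\log s-\tilde f^*\eta_1^0+\tilde g^*\eta_2^0 .$$
The right side has at most simple poles, so $h$ has no poles.

We claim that the characteristic of $h$ is negligible. In Setting II it is zero. In Setting I, the lemma on the logarithmic derivative gives $T(r,h')=O(\log r+\log T)$ outside a set of finite measure. If $h'$ is a polynomial, the claim is clear. Otherwise $\log r=o(T(r,h'))$, and so $T(r,h')=O(\log T)$. The Poisson--Jensen formula and Borel's growth lemma give $\log M(r,h')=O(T(r,h')^2)$ outside a set of finite logarithmic measure. Integrating $h'$, we get $T(r,h)=O(\log^2T)$.

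Now take three points of $C_1$ with $\theta=-1$. By the second main theorem, their preimage under $\tilde f$ is not negligible. On this preimage, $\tilde g$ takes values in the finite set where $\theta<0$, by \eqref{pq}. So $h$ takes only finitely many values there, which contradicts the first main theorem.
\end{proof}

\begin{proposition}\label{alg}
The functions $F$ and $G$ are algebraic.
\end{proposition}

\begin{proof}
The monodromy group of $F$ is a quotient of the fundamental group of the orbifold $(C_1,\nu)$. If $\chi_1>0$, this group is finite, and $F$ is algebraic by Lemma \ref{irr}. The same applies to $G$. So by symmetry we may assume that $\chi_1=0$.

Define $\nu^*$ on $C_2$ as follows. At algebraic points where $\theta>0$ and the numerator of $\theta$ exceeds $1$, set $\nu^*=\infty$. Elsewhere set $\nu^*=\nu$. Let $c'$ be a point of the first kind. By Lemma \ref{loc} and \eqref{pq}, outside a negligible set each $c'$-point of $\tilde g$ is a critical point of $\tilde f$ with an ordinary value. By \eqref{smt}, the $c'$-points therefore form a negligible set. So the Euler characteristic $\chi_2^*$ of $(C_2,\nu^*)$ is non-negative, by the second main theorem.

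Suppose that $\chi_2^*>0$. Then $\chi_2>0$ and $G$ is algebraic. Consider $G$ as a function on its Riemann surface, which is a covering of $C_2=\C\P^1$ with ramification indices $\nu$. The critical points of $G$ other than poles lie over points with $\nu^*=\infty$. There is at most one such point of $C_2$. If it exists, then at most one other point has $\nu>1$, so it has a single preimage. Thus $G$ has at most one finite critical value, and hence only one pole. This is impossible, since $G$ has poles over three points with $\theta=-1$. Therefore $\chi_2^*=0$.

Both orbifolds $(C_1,\nu)$ and $(C_2,\nu^*)$ are now Euclidean. Let $w_1,w_2$ be their flat coordinates. Then $(dw_1)^{12}$ is a meromorphic $12$-differential of order $-12(1-1/\nu(c))$ at each point $c$, and similarly for $w_2$. The pull-backs $(w_1')^{12},(w_2')^{12}\in\M$ have negligible proximity functions. Their poles have order at most $12$ and occur only where a multiplicity is less than $\nu$ or $\nu^*$, so they are negligible too. Let $\mathcal K$ be the algebraic closure of the differential field of elements of $\M$ with negligible characteristic. We have shown that $w_1',w_2'\in\mathcal K$. On the other hand, $f\notin\mathcal K$.

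Denote differentiation with respect to $w_1$ or $w_2$ by a dot. The functions $L_1=\ddot F/\dot F$ and $L_2=\ddot G/\dot G$ are algebraic. They are non-constant, since they have poles at points with $\theta=-1$ and $\nu=1$. Set $\partial=(w_1')^{-1}d/dz$ and $\kappa=w_2'/w_1'$. By \eqref{FG},
$$\kappa_1:=\frac{\partial\kappa}{\kappa}=L_1-\kappa L_2,\qquad \kappa_2:=\partial\kappa_1=\dot L_1-\kappa^2\dot L_2-\kappa\kappa_1L_2 .$$
The elements $\kappa,\kappa_1,\kappa_2$ lie in $\mathcal K$. They are algebraic functions of $f,g,\kappa$, which are algebraically independent by Lemma \ref{first}. Since $f\notin\mathcal K$, the elements $\kappa,\kappa_1,\kappa_2$ are algebraically dependent. Hence the Jacobian of $\kappa_1,\kappa_2$ with respect to $w_1,w_2$, for fixed $\kappa$, vanishes. This Jacobian equals
$$\kappa\dot L_1\dot L_2\Big[\Big(\frac{\ddot L_1}{\dot L_1}-L_1\Big)-\kappa\Big(\frac{\ddot L_2}{\dot L_2}-L_2\Big)\Big].$$
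As $\kappa$ is transcendental over $\C(f,g)$, both expressions in parentheses vanish. So $\ddot L_1/\dot L_1=\ddot F/\dot F$, and $F$ is an affine function of $L_1$. Similarly, $G$ is an affine function of $L_2$.
\end{proof}

\noindent{\it Proof of Proposition \ref{main}.} By Proposition \ref{alg}, equality \eqref{FG} is an algebraic relation between $f$ and $g$ whose degree is bounded in terms of $F$ and $G$. In Setting I this contradicts the algebraic independence of $f,g$. In Setting II it contradicts the fact that the degrees of the $D_i$ tend to infinity. \qed

\section{Equality $x^{-1}(S)=y^{-1}(S')$ on compact curves}

In this section we prove the following statement.

\begin{proposition}\label{cur}
There exists an absolute constant $n_0\geq 10^4$ with the following property. Let $x,y$ be non-constant functions on a compact Riemann surface $D$ of genus at most one such that $\C(x)\cap\C(y)=\C$. Let $S,S'$ be finite sets with at least $n_0$ elements each. Suppose that the symmetric difference $\mathcal D$ of $x^{-1}(S)$ and $y^{-1}(S')$ has at most two points, and is empty if $D$ has genus one. Then $\mathcal D\ne\emptyset$, and there exist rational functions $P,Q$ and a non-constant $u\in\C(D)$ such that $(P(x),Q(y))$ is equal to $(u^2,(u+1)^2)$ or to $(u+1/u,\,u+c/u)$ with $c\in\C^*$.
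\end{proposition}

The conclusion is symmetric in $x,y$, up to changes of $u,P,Q$. So we may assume that $n=|S|\le|S'|=m$, and also that $S\subset\C$. The Riemann--Hurwitz formula gives $(m-2)\deg y\le n\deg x+2$, whence $\deg y\le2\deg x$. Throughout the section $n$ is assumed to be larger than a suitable absolute constant.

\subsection{The graph of the correspondence}

Let $\L$ be an algebraic closure of $\C(D)$. Let $\G_1,\G_2$ be its Galois groups over $\C(x),\C(y)$, and let $\G$ be the group they generate. The fixed field of $\G$ is $\C$, so the orbit $\O=\G x\subset\L$ is infinite. Join $\gamma x$ and $\gamma\gamma_2x$ by an edge for all $\gamma\in\G$, $\gamma_2\in\G_2$. This makes $\O$ a connected, locally finite graph on which $\G$ acts transitively. Denote by $B_R$ the ball of radius $R$ centered at $x$, and by $\Delta(R)$ its cardinality.

Such a graph contains a bi-infinite geodesic $\Lambda$. Placing disjoint balls along $\Lambda$, we get
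\begin{equation}\label{pack}\Delta(R)\ge\Big\lfloor\frac{2R+1}{2j+1}\Big\rfloor\Delta(j).\end{equation}

\begin{lemma}\label{gr}
If some vertex is at distance greater than $2j$ from $\Lambda$, then $\Delta(3j+1)\ge4\Delta(j)$. Consequently, either $\O$ has two ends, or $\Delta(R)\ge R^{5/4}/2$ for all $R$.
\end{lemma}

\begin{proof}
Take a vertex $v$ at distance exactly $2j+1$ from $\Lambda$, and a nearest vertex $v_0\in\Lambda$. Consider the balls of radius $j$ centered at $v$, at $v_0$, and at the two vertices of $\Lambda$ at distance $2j+1$ from $v_0$. They are disjoint and lie in a ball of radius $3j+1$.

If all vertices are within a bounded distance of $\Lambda$, then $\O$ has two ends. Otherwise $\Delta((3^i-1)/2)\ge4^i$ for all $i$, and $\log_34>5/4$.
\end{proof}

\begin{lemma}\label{path}
Let $v\in B_R$, $R\ge1$. Then there exists a curve $Z$ on which $x$ and $v$ are functions of the same degree $\delta$, with the following properties. Their ramification divisors have degree at most $6R\delta$, and there are at most $4R\delta$ points at which exactly one of them lies in $S$.
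\end{lemma}

\begin{proof}
There is a chain $x=x_0,y_1,x_1,\dots,y_R,x_R=v$ in which the pairs $(x_{i-1},y_i)$ and $(x_i,y_i)$ are $\G$-conjugate to $(x,y)$. Let $Z$ correspond to the compositum of the $2R$ resulting conjugates of $\C(D)$. All $x_i$ have the same degree $\delta$ on $Z$, and each of the $2R$ maps $Z\to D$ has degree $\delta/\deg x$. Here and below in this proof, $\deg x$ and $\deg y$ are taken on $D$.

The ramification divisor of a base change is bounded by the pull-back of the original ramification divisor. So the ramification divisor of $x_0$ has degree at most $R(2\deg x+2\deg y)\delta/\deg x\le6R\delta$. The same holds for $x_R$. A point at which exactly one of $x_0,x_R$ lies in $S$ is sent into $\mathcal D$ by one of the $2R$ maps.
\end{proof}

\subsection{Invariant differentials}

\begin{lemma}\label{inv}
If $\O$ does not have two ends, then there exists a non-zero $\G$-invariant $k$-differential for some $k\geq 1$.
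\end{lemma}

\begin{proof}
For $v,w\in\O$ set
$$\rho(v,w)=d\log\frac{U(v)^2\,dw}{U(w)^2\,dv},\qquad a(v,w)=\Big(\frac{dw}{dv},\frac{\rho(v,w)}{dv}\Big).$$
With the group law $(s,r)(s_1,r_1)=(ss_1,r+sr_1)$, we have $a(v,w)a(w,w_1)=a(v,w_1)$. Take a non-zero polynomial $\Psi$ satisfying \eqref{psi} for the pair of sets $S,S$. For $b=(s,r)$ we write $\Psi(v,w;b)$ instead of $\Psi(v,w;1,s,r)$.

Let $v\in B_R$, and consider the $60$-differential $\Psi(x,v;dx,dv,\rho(x,v))$ on the curve $Z$ of Lemma \ref{path}. It has at most $(0.9n+O(R))\delta$ poles, and $2g(Z)-2\le6R\delta$. It vanishes at the common simple $S$-points of $x$ and $v$, and there are at least $(n-O(R))\delta$ of these. The implied constants are absolute. Hence there is an absolute constant $c_0>0$ such that
\begin{equation}\label{ball}\Psi(v,w;a(v,w))=0\quad\text{whenever }\ {\rm dist}(v,w)\le c_0n.\end{equation}

Let $\xi$ be a new variable, fixed by $\G$. For $w\in\O$ define
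$$\Psi_w(b)=\Psi(\xi,w;b\,a(x,w)).$$
This is a non-zero polynomial of degree at most $60$ in $s,r$, with coefficients in $\L[\xi]$. Such polynomials lie in a space of dimension $1891$ over $\L(\xi)$. For $\gamma\in\G$ acting on the coefficients, we have
\begin{equation}\label{eqv}(\gamma\Psi_w)(b)=\Psi_{\gamma w}(b\,a(\gamma x,x)).\end{equation}

Let $\F_j(v)$ be the $\L(\xi)$-span of the $\Psi_w$ with ${\rm dist}(v,w)\le j$. By \eqref{eqv}, its dimension does not depend on $v$. So for some $j\le1891$ we have $\F_j(v)=\F_{j+1}(v)$ for all $v$. Then $\F_j(v)$ is the same for neighbouring vertices, and therefore it equals the span $\F$ of all the $\Psi_w$.

We claim that $\F$ contains no monomial $s^i$. Choose a basis $\Psi_{w_1},\dots,\Psi_{w_l}$ of $\F$ with $w_1,\dots,w_l\in B_{1891}$, and a non-zero maximal minor of its matrix of coefficients. This minor is a polynomial in $\xi$ of degree less than $851n$. By Lemma \ref{gr}, $\Delta(\lfloor c_0n\rfloor-1891)>851n$. So the minor does not vanish at $\xi=v$ for some $v$ in the ball of this radius. If $s^i\in\F$, then by Cramer's rule we may substitute $\xi=v$ and $b=a(v,x)$ in the expression of $s^i$ through the basis. By \eqref{ball} we obtain $(dx/dv)^i=0$, which is absurd.

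Order the monomials first by total degree and then by degree in $r$. Let $\varphi\in\F$ be the element with the smallest leading monomial; it is unique up to a factor. Right translations preserve leading monomials and homogeneous components. So \eqref{eqv} shows that $\gamma\varphi(b)$ is proportional to $\varphi(b\,a(\gamma x,x))$.

If $\varphi$ does not involve $r$, then it has two non-zero coefficients $\varphi_i,\varphi_j$ with $i<j$, and $(\varphi_j/\varphi_i)(dx)^{j-i}$ is $\G$-invariant. Substituting a general complex number for $\xi$, we are done.

Otherwise, take a homogeneous component of $\varphi$ involving $r$, and let $t$ be the arithmetic mean of its finite roots $r/s$. Substitute a general complex number for $\xi$ in $t$. Then $\gamma(t\,dx)-t\,dx=\rho(x,\gamma x)$. Thus the form $\eta_1=t\,dx+2\,d\log U(x)$ satisfies $\gamma\eta_1-\eta_1=d\log(d(\gamma x)/dx)$. Therefore $\eta_1$ is fixed by $\G_1$, and $\eta_2=\eta_1-d\log(dx/dy)$ is fixed by $\G_2$. So we may write
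$$\eta_1=dR_1(x)+\sum\lambda_i\,d\log(x-a_i),\qquad \eta_2=dR_2(y)+\sum\mu_j\,d\log(y-b_j),$$
with rational $R_1,R_2$. The function $R_1(x)-R_2(y)$ has no poles on $D$. Since $\C(x)\cap\C(y)=\C$, both $R_1$ and $R_2$ are constant.

The residues of $\eta_1-\eta_2$ on $D$ are integers. Let $\tau:\C\to\Q$ be any $\Q$-linear map with $\tau(1)=0$. For sufficiently divisible $k$, the functions $\prod(x-a_i)^{k\tau(\lambda_i)}$ and $\prod(y-b_j)^{k\tau(\mu_j)}$ have the same divisor, and hence are constant. It follows that all $\lambda_i,\mu_j$ are rational. For suitable $k$, the differential $\prod(x-a_i)^{-k\lambda_i}(dx)^k$ is then a constant multiple of $\prod(y-b_j)^{-k\mu_j}(dy)^k$, so it is $\G$-invariant.
\end{proof}

\begin{lemma}\label{count}
If there exists a non-zero $\G$-invariant $k$-differential $\Omega$, then $\Delta(\lfloor N/44\rfloor)\le2kN$ for some real number $N\ge n-2$.
\end{lemma}

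\begin{proof}
The differential $\Omega$ is defined on the $x$-line. Set $\theta(c)=1+{\rm ord}_c\Omega/k$, so that $\sum(1-\theta(c))=2$. Let $\mathcal C$ consist of all points with $\theta>1$ together with the points of $S$ with $\theta>0$. Set $\mu(c)=\max(\theta(c),1)$ and $N=\sum_{c\in\mathcal C}\mu(c)$. The number of points with $\theta\le0$ is at most $2+\sum_{\theta(c)>1}(\theta(c)-1)$. Hence $N\ge n-2$.

Let $R=\lfloor N/44\rfloor$ and $v\in B_R$. For $c\in\mathcal C$, let $\pi(v,c)$ be the proportion of the fiber $x=c$ on $Z$, counted with multiplicities, at which $v\notin\mathcal C$. Suppose that at such a point $x,v$ take the values $c,c'$ with multiplicities $p,q$. The invariance of $\Omega$ gives $p\theta(c)=q\theta(c')$. So $0<\theta(c')\le1$ and $c'\notin S$. If $\theta(c)>1$, then $q\geq 2$ and $p\mu(c)\le q\le2(q-1)$. Otherwise $c\in S$ and $\mu(c)=1$. Therefore Lemma \ref{path} gives
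$$\sum_{c\in\mathcal C}\mu(c)\pi(v,c)\le12R+10R\le N/2.$$
Averaging over $v$, we find $c\in\mathcal C$ such that $\sum_{v\in B_R}(1-\pi(v,c))\ge\Delta(R)/2$.

Embed $\L$ in the field of Puiseux series at $x=c$. Since $B_R$ is $\G_1$-invariant, the last sum is the number of those $v\in B_R$ whose value at $c$ is a point $c'\in\mathcal C$. In suitable local coordinates $X,Y$ at $c,c'$, the differential $\Omega$ equals $(dX^{\theta(c)})^k$ and $(dY^{\theta(c')})^k$. Hence $Y(v)^{k\theta(c')}=X^{k\theta(c)}$, which leaves at most $k\theta(c')$ possibilities for $v$. Summing over $c'$, we get $\Delta(R)/2\le kN$.
\end{proof}

The next lemma is in the spirit of the results on essential forms in \cite{HI}.

\begin{lemma}\label{desc}
If there exists a non-zero $\G$-invariant pluri-differential $\Omega$, then $\L$ contains a $\G$-stable function field $K_0$ of a curve of genus at most one, on which $\G$ acts through an infinite group $\Gamma$. If the genus is zero, then $K_0=\C(u)$, where $\Gamma$ consists either of maps $u\mapsto cu^{\pm1}$ or of affine maps.
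\end{lemma}

\begin{proof}
Let $\omega$ be a $1$-form which is a root of $\Omega$. Set $K_1=\C(x,\omega/dx)$ and $K_2=\C(y,\omega/dy)$. These are cyclic extensions of $\C(x)$ and $\C(y)$. Let $Z_1,Z_2,Z_{12}$ be the curves of $K_1,K_2,K_1K_2$, with the poles of $\omega$ removed. The groups $H^1(Z_i,\Q)$, $i=1,2$, are mixed Hodge substructures of $H^1(Z_{12},\Q)$.

Let $\mathcal H$ be the smallest Hodge substructure whose complexification contains the class of $\omega$. It lies in both $H^1(Z_i,\Q)$. It is stable under both Galois groups, since these multiply $\omega$ by roots of unity. The Hodge subspace $F^1\mathcal H$ consists of logarithmic forms. So $\mathcal V=F^1\mathcal H+\C\omega$ is a $\G$-stable space of forms defined over both $K_1$ and $K_2$.

If $\dim\mathcal V\ge2$, let $K_0$ be generated by the ratios of elements of $\mathcal V$. If $\mathcal H=0$, then $\omega=du$ with $u\in K_1\cap K_2$, and we set $K_0=\C(u)$. In the remaining case $F^1\mathcal H=\C\omega$. Then $\mathcal H$ is either of rank one and weight two, or of rank two and weight one. So the periods of $\omega$ on $Z_1$ and $Z_2$ lie in a discrete group $\Pi\subset\C$, which can be chosen stable under the roots of unity mentioned above. We then take for $K_0$ the pull-back under $\int\omega$ of the function field of the algebraic group $\C/\Pi$.

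In all cases $K_0\subset K_1\cap K_2$ is $\G$-stable and $K_0\neq\C$. The image $\Gamma$ of $\G$ is infinite, since its fixed field is $\C$. So the genus of $K_0$ is at most one. The norm of $\Omega$ from $K_1K_2$ to $K_0$ is a power of its norm from each $K_i$, and hence is $\Gamma$-invariant. In genus zero, the zeros and poles of this norm form a non-empty finite $\Gamma$-invariant set. Such a set has one or two points, which gives the last assertion.
\end{proof}

\subsection{Proof of Proposition \ref{cur}}

Let us show first that $\O$ has two ends. If not, Lemmas \ref{inv} and \ref{desc} apply. Let $\omega$ be, according to the case in Lemma \ref{desc}, a non-zero holomorphic form, $du/u$, or $du$. The group $\Gamma$ is generated by the finite images $\Gamma_1,\Gamma_2$ of $\G_1,\G_2$. So it acts on $\omega$ through the group of $k$-th roots of unity for some $k$. Applying Lemma \ref{count} to $\omega^k$, we obtain
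\begin{equation}\label{fin}\Delta(\lfloor N/44\rfloor)\le2kN,\qquad N\ge n-2.\end{equation}
If $k\le6$, this contradicts Lemma \ref{gr}.

If $k>6$, then $\Gamma$ is affine, and $\Gamma_1,\Gamma_2$ are non-trivial rotation groups with different centers. The commutator of their generators is a translation by some $t\ne0$. Conjugating it by elements of $\Gamma_1\Gamma_2$, we obtain each translation by $\zeta t$, $\zeta^k=1$, as a word of length at most $8$ in $\Gamma_1\cup\Gamma_2$. The $kJ^2$ translations by
$$\zeta\,(i_1+i_2e^{2\pi i/k})\,t,\qquad\zeta^k=1,\quad1\le i_1,i_2\le J,$$
are distinct, and so they lie in distinct cosets of $\Gamma_1$. Hence $\Delta(16J)\ge kJ^2$, which again contradicts \eqref{fin}.

Thus $\O$ has two ends, and we can use the following standard construction (cf. \cite{Ab}). Let $\G^+$ be the subgroup fixing both ends, and let $\O^+$ be a set of vertices with finite boundary which separates the ends. The formula
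$$\gamma\mapsto|\gamma\O^+\setminus\O^+|-|\O^+\setminus\gamma\O^+|$$
defines a homomorphism $\G^+\to\Z$, whose absolute value tends to infinity together with ${\rm dist}(x,\gamma x)$. Its kernel $\mathcal N$ is normal in $\G$ and has finite orbits. It contains $\G_i\cap\G^+$, because $\G_i$ has finite orbits.

Consequently, the fixed field $K_0$ of $\mathcal N$ is $\G$-stable and different from $\C$, and each $\G_i$ acts on it through a group of order at most two. These two groups generate an infinite group $\Gamma$, so they are generated by distinct involutions $\iota_1,\iota_2$. Therefore $\G_1\cap\G_2$ acts trivially on $K_0$, that is, $K_0\subset\C(x,y)$. The fixed fields of $\iota_1,\iota_2$ in $K_0$ lie in $\C(x),\C(y)$ respectively.

Suppose that $K_0$ has genus one. Then so does $D$, and $\mathcal D=\emptyset$. The set of places of $\L$ at which $x\in S$ is then $\G$-invariant, so its image on the curve of $K_0$ is a finite $\Gamma$-invariant set. This is impossible for an infinite group of automorphisms of an elliptic curve. So $K_0=\C(u)$. Choosing $u$ suitably, we may assume that $\iota_1,\iota_2$ are $u\mapsto-u$, $u\mapsto-u-2$, or else $u\mapsto1/u$, $u\mapsto c/u$. Their invariants give the required $P$ and $Q$.

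It remains to exclude $\mathcal D=\emptyset$. One of the differentials $(du)^2$, $(du/u)^2$ is invariant, so \eqref{fin} holds with $k=2$. By \eqref{pack}, we get $\Delta(j)\le C(2j+1)$ for $j\le N/44$, where $C$ is absolute. Fix $i$ with $4^i>C3^i$. By Lemma \ref{gr}, for some $j<3^i$ all vertices lie within distance $2j$ of $\Lambda$. Hence $\Delta(J)\le(2J+4j+1)\Delta(2j)\le C'J$ for all $J\geq1$, where $C'$ is absolute.

So infinitely many spheres centered at $x$ have at most $2C'$ vertices. Choose a vertex $v$ in each of them. The pairs $(x,v)$ define distinct irreducible curves of bidegree at most $(2C',2C')$. If $\mathcal D=\emptyset$, then each of these curves contains at least $n$ points of the finite set $S\times S$, and two of them contain the same points. B\'ezout's theorem gives $n\le8C'^2$, which is false for large $n$. \qed

\section{Equality $f^{-1}(S)=g^{-1}(S')$ and entire curves}

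\noindent{\it Proof of Theorem \ref{t3}.} Condition 2) implies \eqref{hyp} directly. Suppose that 1) holds. Integrating the second main theorem of Ahlfors \cite[Chapter 5]{Ha}, we see that the distinct $S$-points of $f$ have counting function at least $(n-2)T_f-O(\mathcal L+1)$. Counted with multiplicities, they have counting function at most $nT_f+O(1)$. Therefore the simple $S$-points have counting function at least $(n-4)T_f-O(\mathcal L+1)$. The same applies to $g$, and so
$$\bN\ge\tfrac12\Sigma-2T-O(\mathcal L+1)\ge(\tfrac12-\varepsilon)\Sigma-O(\mathcal L+1).$$

By Proposition \ref{main}, $f$ and $g$ are algebraically dependent. Thus $f=x\circ h$ and $g=y\circ h$, where $h$ maps $\C$ to the normalization $D$ of an irreducible curve. By the Picard theorem, $D$ has genus at most one. We have $T_f=T_h\deg x+O(1)$ and $T_g=T_h\deg y+O(1)$, and each point of $D$ contributes at most $T_h+O(1)$ to $\bN$. So \eqref{hyp} shows that the curve is exceptional. By Proposition \ref{main}, there are only finitely many such curves. \qed

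\medskip
\noind{}\noindent{\it Proof of Theorem \ref{t1}.} By Theorem \ref{t3}, we have $f=x\circ h$ and $g=y\circ h$ as above. The map $h$ omits at most two points of $D$, and it omits none if $D$ has genus one. The sets $x^{-1}(S)$ and $y^{-1}(S')$ coincide on $h(\C)$. If $\C(x)\cap\C(y)\ne\C$, we obtain \eqref{PQ}. Otherwise Proposition \ref{cur} gives \eqref{con}, with $u\circ h$ in place of $h$. \qed

\medskip
\noindent{\it Proof of Theorem \ref{t2}.} The sufficiency is clear. Suppose that $x^{-1}(S)=y^{-1}(S')$. By Proposition \ref{cur} and L\"uroth's theorem, $\C(x)\cap\C(y)=\C(t)$ for some non-constant $t=P(x)=Q(y)$. Consider the Galois closure of the covering $t$. Its group is generated by the stabilizers of $x$ and of $y$. On this closure, the set where $x\in S$ coincides with the set where $y\in S'$, so it is invariant under both stabilizers. Hence it has the form $t^{-1}(K)$, and therefore $S=P^{-1}(K)$ and $S'=Q^{-1}(K)$. \qed

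\medskip
\noindent{\it Proof of Theorem \ref{t4}.} In the first case, let $n$ be the degree of $X$, and let $S,S'$ be the zero sets of the forms $U,V$. Since $X$ is smooth, these forms have no multiple factors. Given a non-constant entire curve in $X$, set $f=(x_0:x_1)$ and $g=(x_2:x_3)$. If $f$ or $g$ is constant, the curve lies in a plane section. This section is either smooth of degree $n$, which is excluded by the Picard theorem, or is a union of some of the $n^2$ lines $U=V=0$.

Suppose that $f,g$ are non-constant. Comparing the orders of $U(x_0,x_1)$ and $V(x_2,x_3)$, we see that at each point the multiplicity of $f$ over $S$ is congruent modulo $n$ to the multiplicity of $g$ over $S'$. So condition 1) of Theorem \ref{t3} holds.

In the second case, let $S,S'$ be the sets of branch points, and let $f,g$ be the projections of the entire curve to $Y_1/\Gamma$, $Y_2/\Gamma$. If one of them is constant, the curve lies in a fiber over a branch point, since the other fibers have genus greater than one. Suppose that $f,g$ are non-constant and $g(z)\notin S'$. Then $Y_1\times Y_2\to X$ is \'etale over the image of $z$, so $f$ lifts to $Y_1$ near $z$. Hence $z$ is not a simple $S$-point of $f$. By symmetry, condition 1) holds again.

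In both cases the map $(f,g)$ is induced by a generically finite rational map from $X$ to $\C\P^1\times\C\P^1$. By Theorem \ref{t3}, all entire curves therefore lie in a fixed finite union of algebraic curves. By the Picard theorem, only the components of genus at most one are needed. \qed

\medskip
In conclusion, let us indicate what remains open. We have not tried to optimize the constant $10^4$, and the value of $n_0$ given by Section 4, although effective, is much larger. The best constants are presumably small. Furthermore, Theorem \ref{t1} reduces the problem about large sets to curves with separated variables, but it does not list the pairs $P,Q$ for which \eqref{PQ} is solvable. For progress on that problem see \cite{P3}, \cite{BKN}.

\begin{thebibliography}{99}
\bibitem{Ab} H. Abels, {\it Specker-Kompaktifizierungen von lokal kompakten topologischen Gruppen}, Math. Z. 135 (1974).
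\bibitem{BKN} A. Behajaina, J. K\"onig, D. Neftin, {\it The Davenport--Lewis--Schinzel problem on the reducibility of $f(X)-g(Y)$}, arXiv:2603.27728.
\bibitem{Be} J. Bella\"iche, {\it On self-correspondences on curves}, Algebra Number Theory 17 (2023).
\bibitem{Br} M. Brunella, {\it Courbes enti\`eres et feuilletages holomorphes}, Enseign. Math. 45 (1999).
\bibitem{DE} J.-P. Demailly, J. El Goul, {\it Hyperbolicity of generic surfaces of high degree in projective 3-space}, Amer. J. Math. 122 (2000).
\bibitem{Di} T.-C. Dinh, {\it Ensembles d'unicit\'e pour les polyn\^omes}, Ergodic Theory Dynam. Systems 22 (2002).
\bibitem{FR} G. Frank, M. Reinders, {\it A unique range set for meromorphic functions with 11 elements}, Complex Variables 37 (1998).
\bibitem{Fu} H. Fujimoto, {\it On uniqueness of meromorphic functions sharing finite sets}, Amer. J. Math. 122 (2000).
\bibitem{GRR} J. Grivaux, J. Restrepo Velasquez, E. Rousseau, {\it On Lang's conjecture for some product-quotient surfaces}, Ann. Sc. Norm. Super. Pisa 18 (2018).
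\bibitem{Gr} F. Gross, {\it Factorization of meromorphic functions and some open problems}, Lecture Notes in Math. 599, Springer, 1977.
\bibitem{Ha} W. K. Hayman, {\it Meromorphic functions}, Clarendon Press, 1964.
\bibitem{HI} E. Hrushovski, M. Itai, {\it On model complete differential fields}, Trans. Amer. Math. Soc. 355 (2003).
\bibitem{Jo} J.-P. Jouanolou, {\it Hypersurfaces solutions d'une \'equation de Pfaff analytique}, Math. Ann. 232 (1978).
\bibitem{Kr} R. Krishnamoorthy, {\it Correspondences without a core}, Algebra Number Theory 12 (2018).
\bibitem{Mc} M. McQuillan, {\it Diophantine approximations and foliations}, Publ. Math. IH\'ES 87 (1998).
\bibitem{Na} A. Nadel, {\it Hyperbolic surfaces in $\P^3$}, Duke Math. J. 58 (1989).
\bibitem{NW} J. Noguchi, J. Winkelmann, {\it Nevanlinna theory in several complex variables and Diophantine approximation}, Springer, 2014.
\bibitem{P1} F. Pakovich, {\it Algebraic curves $P(x)-Q(y)=0$ and functional equations}, Complex Var. Elliptic Equ. 56 (2011).
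\bibitem{P2} F. Pakovich, {\it On polynomials sharing preimages of compact sets, and related questions}, Geom. Funct. Anal. 18 (2008).
\bibitem{P3} F. Pakovich, {\it Lower bounds for genera of fiber products}, Israel J. Math.
\end{thebibliography}

\end{document}
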